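\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
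\newcommand{\cB}{\mathcal{B}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\eu}{\mathrm{eu}}

\title{Isolated symplectic singularities without symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The familiar isolated symplectic singularities with simply connected link have many symmetries.
We show that there need be none at all.
To suitable weights $\lambda$ of a simple Lie algebra $\g$ of type $D_{2k}$, $E_7$ or $E_8$ we attach a four-dimensional isolated symplectic singularity, by cutting a single $G\times\Gm$-orbit in $\g\oplus V(\lambda)$ with a subregular Slodowy slice.
These singularities are factorial and pairwise non-isomorphic, and their links are simply connected.
No non-trivial reductive group, not even a finite one, acts on them faithfully and symplectically.
Combined with a recent theorem of Odaka, this gives $3$-Sasakian metrics with isometry group exactly $\SO(3)$ on simply connected $7$-manifolds of infinitely many homotopy types.
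The associated self-dual Einstein orbifolds have trivial isometry group.
A variant of the construction produces a six-dimensional singularity with no continuous symmetry.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\subsection{Symmetries of isolated symplectic singularities}

Let $(X,0)$ be a normal isolated singularity over $\C$, of dimension at least four, whose smooth locus carries a symplectic form.
Then $X$ is a symplectic singularity in the sense of Beauville \cite[(1.2)]{Bea}, and its link has finite fundamental group \cite{Bra}.
The essential case is therefore that of a simply connected link, and Beauville asked which singularities occur there \cite[(4.3)]{Bea}.
For twenty years the only examples were closures of minimal nilpotent orbits.
They were followed by the four-dimensional family of \cite{BBFJLS}, Namikawa's toric hyperk\"ahler examples \cite{Nam}, Berry's example on a partial resolution of $\C^4/G_5$ \cite{Ber}, and the Coulomb branches of \cite{BLSS}.
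Each of these comes with a Hamiltonian action of a non-trivial torus.

The same pattern is seen in Riemannian geometry, where such singularities appear as cones over $3$-Sasakian manifolds.
The standard $3$-Sasakian $7$-manifolds are toric \cite{BGMR} or of cohomogeneity one \cite{GWZ}.
The compact self-dual Einstein orbifolds of \cite{GN,Hit,BGP,BP} all have Killing fields, and Boyer, Galicki and Piccinni remarked in \cite{BGP} that they knew of no example with discrete isometry group.

By a \emph{symmetry} of a symplectic singularity we mean a faithful symplectic action of a non-trivial reductive group, possibly finite.
(Unipotent automorphisms must be disregarded, since Hamiltonians vanishing to high order always provide them.)
In the spirit of \cite{BGP}, we consider:

\begin{question}
Must an isolated symplectic singularity with simply connected link have a symmetry?
If not, are the exceptions finite in number in each dimension?
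\end{question}

The closest earlier work is that of Hanany, Kumaran, Liu and Schedler \cite{HKLS}.
They obtain isolated singularities as Higgs branches of $\mathrm{SU}(2)$ gauge theories, that is, as Hamiltonian reductions of vector spaces by $\SL_2$.
For a multiplicity-free representation such as $S^7\C^2\oplus\C^2$, the centralizer of $\SL_2$ in the symplectic group is finite, so the reduction has no evident continuous symmetry.
We therefore claim no priority for the bare existence of a four-dimensional example without \emph{continuous} symmetry.
However, there are only finitely many such reductions in each dimension, and the one just named has an obvious involution.

\subsection{Singularities without symmetries}\label{introconstr}

We answer both parts of the Question in the negative.
Let $G$ be an adjoint simple group of rank $r$, of type $D_r$ with $r\geq 6$ even, $E_7$ or $E_8$, and let $\g$ be its Lie algebra.
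Call a weight $\lambda=\sum\lambda_i\varpi_i$ \emph{admissible} if:
\begin{itemize}
\item it lies in the root lattice;
\item the $\lambda_i$ are positive, with greatest common divisor $1$;
\item in type $D_r$, we have $\lambda_{r-1}\neq\lambda_r$.
\end{itemize}
There are infinitely many admissible weights in each type.

Let $m$ be the height of $\lambda$ and let $V=V(\lambda)$ be the simple module of highest weight $\lambda$.
Let $\Gm$ act on $\g\oplus V$ with weights $2$ and $2m-4$.
Regarding $\lambda$ as a semisimple element of $\g$, we form the orbit
\begin{equation}\label{orbit}
\Omega_\lambda=(G\times\Gm)\cdot\big(\lambda,\; v_\lambda-2\kappa(\lambda)+v_{-\lambda}\big)\subset\g\oplus V.
\end{equation}
Here $v_{\pm\lambda}$ are extreme weight vectors and $\kappa:\g\to V$ is a covariant of degree $m$, normalized as in \S\ref{involution}.
Let $\cS$ be a Slodowy slice to the subregular nilpotent orbit.
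We define $X(\lambda)$ to be the normalization of the closure of $\Omega_\lambda\cap(\cS\times V)$.

\begin{maintheorem}
Let $\lambda$ be admissible.
\begin{itemize}
\item[(a)] $X(\lambda)$ is a conical symplectic variety of dimension four, whose singular locus is its vertex.
\item[(b)] Its link is simply connected, with second homology group $(\Z/2)^j$ for some $r-3\leq j\leq r-1$. The analytic local ring at the vertex is factorial.
\item[(c)] The automorphism group of the completed local ring at the vertex is the semidirect product of the dilations $\Gm/\{\pm1\}$ and a pro-unipotent group. In particular, $X(\lambda)$ has no symmetry.
\item[(d)] If $X(\lambda)$ and $X(\lambda')$ are formally isomorphic at their vertices, for admissible weights of $\g$ and $\g'$, then some isomorphism of Dynkin diagrams carries $\lambda$ to $\lambda'$.
\end{itemize}
\end{maintheorem}

In type $E_8$, for instance, every coprime $8$-tuple of positive integers gives a different singularity.

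\subsection{Einstein metrics}

The isometry group of a $3$-Sasakian manifold always contains $\Sp(1)$ or $\SO(3)$.
In a recent preprint, Odaka \cite{Oda} has shown that every symplectic singularity is a hyperk\"ahler cone, building on \cite{NO,XZ}.
With this input we obtain examples whose isometry group is as small as possible.

\begin{corollary}\label{metriccor}
For each admissible $\lambda$ there is a compact simply connected $3$-Sasakian $7$-manifold $\Sigma(\lambda)$ with full isometry group $\SO(3)$.
Infinitely many homotopy types occur.

The quotient $\Sigma(\lambda)/\SO(3)$ is a compact self-dual Einstein orbifold of positive scalar curvature.
It has trivial orbifold fundamental group, trivial isometry group, and no non-zero Killing field on any open subset.
\end{corollary}

\subsection{A six-dimensional example}

Replacing the Slodowy slice by a Hamiltonian reduction, we find that continuous symmetries can also be absent in the next dimension.

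\begin{theorem}\label{sixthm}
There is a six-dimensional isolated symplectic singularity with simply connected link on which no non-trivial torus acts faithfully and symplectically.
It is the cone over a simply connected $3$-Sasakian $11$-manifold whose isometry group has dimension three.
\end{theorem}

This example does have an action of $\mathfrak{S}_5$.
We do not know what happens in dimension eight or more.
Odaka's theorem is used only for Cor.~\ref{metriccor} and the last sentence of Thm.~\ref{sixthm}.

\subsection{Related constructions}

The description of $X(\lambda)$ by the orbit \eqref{orbit} follows an idea of Fu, Juteau, Levy and Sommers \cite[\S 3]{FJLS}.
When the orbits of a group have codimension one, adjoining the dilations produces a dense orbit, so that a whole singularity is encoded in one vector.
They use this to recognize known finite quotients among Slodowy slice singularities.
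In particular, they describe the quotient $a_2/\mathfrak{S}_2$ of the minimal orbit closure of $\mathfrak{sl}_3$ by an outer involution in this way.
That description turns out to be the case $\g=\mathfrak{sl}_2$, $m=4$ of \eqref{orbit} (see Remark~\ref{a2remark}).
Here the vector describes a new variety, and we remove the action of $G$ by slicing at a distinguished nilpotent element.

Several other ingredients have precedents.
The involution of \S\ref{involution} is a form of the Gelfand--Graev action \cite{GK}.
The affine blow-up of \S\ref{blowup} is modelled on the description of the universal centralizer in \cite{BFM}, and related blow-ups appear in \cite{BBFJLS,BF}.
The degeneration in \S\ref{closure} imitates one used for Coulomb branches in \cite{BFN}.
Self-dual Einstein orbifolds with a circle action were attached to deformations of simple singularities by Galicki and Nitta \cite{GN}.

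\subsection{Structure of the paper}

In \S\ref{prelim} we recall the geometry of the subregular slice and introduce a smooth symplectic fourfold $M$.
In \S\ref{quotient} we build a large open subset of $X(\lambda)$ from an involution on part of $M$.
The heart of the argument is \S\ref{closure}, where a degeneration to $M$ shows that the singularity is isolated and bounds the degrees of its functions.
The link is studied in \S\ref{topology} and the automorphisms in \S\ref{automorphisms}.
The six-dimensional example occupies \S\ref{six}.
In \S\ref{final} we assemble the proofs of the results stated above.

\section{Preliminaries}\label{prelim}

\subsection{Notation}\label{notation}

Until \S\ref{six}, we keep the notation of \S\ref{introconstr} and assume that $\lambda$ is admissible.
Fix a Borel subalgebra $\mathfrak b=\mathfrak h\oplus\mathfrak n$, with maximal torus $T$ and flag variety $\cB$.
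We identify $\g$ with $\g^*$ by an invariant form $(\, ,)$.
In our types the longest element $w_0$ of the Weyl group $W$ is $-1$.
Hence $V$ has a non-degenerate invariant form $\langle\, ,\rangle$, which is symmetric because $\lambda$ lies in the root lattice.
Note that $\lambda\in\mathfrak h$ is regular.

Write $\lambda$ as a sum of simple roots and let $a$ be the coefficient at the branch node.
Since $\lambda-\rho$ is dominant, $2a$ is at least the corresponding coefficient of $2\rho$.
Let $d$ be the Coxeter number.
The relevant values are as follows (the surface $Y_0$ is defined below).

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
type & $d$ & lower bound for $2a$ & degrees of generators of $\C[Y_0]$ \\
\hline
$D_r$ & $2r-2$ & $(r-2)(r+1)$ & $4,\ 2r-4,\ 2r-2$ \\
$E_7$ & $18$ & $96$ & $8,\ 12,\ 18$ \\
$E_8$ & $30$ & $270$ & $12,\ 20,\ 30$ \\
\hline
\end{tabular}
\end{center}

\noindent In every case,
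\begin{equation}\label{gap}
2a-4>d.
\end{equation}

\subsection{The subregular slice}\label{slice}

Let $\{h,e,f\}$ be an $\mathfrak{sl}_2$-triple with $f$ subregular and $h\in\mathfrak h$ dominant, and let $\cS=f+\g^e$.
The simple root at the branch node vanishes on $h$, and the others take the value $2$.
Thus $\lambda(h)=2m-2a$.
Let $\gamma$ be the cocharacter of $G$ with derivative $h$; we have $\gamma(-1)=1$.
The action $s\cdot x=s^2\gamma(s)x$ of $\Gm$ contracts $\cS$ to $f$.
The word \emph{degree} will refer to this action and its lifts.

Let $\chi:\g\to\mathfrak h/W$ be the adjoint quotient, and set
$$Y=\{(x,t)\in\cS\times\C:\chi(x)=\chi(t\lambda)\},\qquad
\tY=\{(x,t,g\mathfrak b)\in\cS\times\C\times\cB: x\in g(t\lambda+\mathfrak n)\}.$$
We give $t$ degree $2$, and write $Y_0,Y_1,\tY_0$, etc.\ for its fibres.
These varieties are obtained by restricting the Brieskorn--Grothendieck simultaneous resolution to the line $\C\lambda$.
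We need the following standard facts; see \cite{Slo1}, and \cite[\S 4]{Slo2} for the last.

\begin{itemize}
\item[(S1)] $Y$ is a normal threefold. The scheme $Y_0$ is the simple surface singularity of the same type as $\g$. Its coordinate ring has three generators, with the degrees listed above, and one relation, of degree $2d$.
\item[(S2)] The map $t:\tY\to\C$ is smooth. The map $\tY\to Y$ is projective, and is an isomorphism over $Y^\circ:=Y\setminus\{(f,0)\}$.
\item[(S3)] The fibre over $(f,0)$ is a union of projective lines $L_1,\dots,L_r\subset\cB$, one of each simple root type, meeting according to the Dynkin diagram.
\item[(S4)] The map $t:\tY\to\C$ is topologically a trivial bundle, and the inclusion $\bigcup L_i\subset\tY_0$ is a homotopy equivalence.
\end{itemize}

As $-1\in W$, there is an involution $\sigma(x,t)=(x,-t)$ of $Y$.
Let $U=Y/\sigma$ and $q=t^2$.
Since $q=(x,x)/(\lambda,\lambda)$, the ring $\C[U]$ is the image of $\C[\cS]$ in $\C[Y]$, and
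\begin{equation}\label{Ueq}
\C[Y]=\C[U]\oplus t\,\C[U],\qquad \C[U]/(q)=\C[Y_0].
\end{equation}
The fixed locus of $\sigma$ in $Y^\circ$ is the smooth divisor $t=0$.
Hence $U^\circ:=U\setminus\{f\}$ is smooth.

\subsection{A symplectic fourfold}\label{fourfold}

Let $\cC=G\cdot v_\lambda\subset V\setminus\{0\}$, a principal $\C^\times$-bundle over $\cB$.
The Lie algebra of the stabilizer of $v_\lambda$ has orthogonal complement $\C\lambda\oplus\mathfrak n$.
Thus
$$T^*\cC=\{(x,t,v)=(g(t\lambda+n),\,t,\,gv_\lambda): g\in G,\ t\in\C,\ n\in\mathfrak n\},$$
with tautological form $\theta=(t\lambda+n,g^{-1}dg)$.
The moment map for $G$ is $x$, and the moment map for the group $\C^\times$ which scales $v$ is $t$.
We have
\begin{equation}\label{eigen}
x\cdot v=(\lambda,\lambda)\,t\,v.
\end{equation}

Let $M\subset T^*\cC$ be defined by the condition $x\in\cS$.
The slice $\cS$ is a Poisson transversal \cite[\S 3]{GG}, and so is its preimage under any Poisson map \cite{FM}.
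In other words, $M$ is smooth and $\omega=d\theta$ restricts to a symplectic form on it.
It is the complement of the zero section in a line bundle $\cL\subset\tY\times V$, which has degree $-\lambda_i$ on $L_i$.
We let $\Gm$ act on $M$ by
$$s\cdot(x,t,v)=(s^2\gamma(s)x,\ s^2t,\ s^{2m}\gamma(s)v).$$
Then $\omega$ has degree $2$, and $-1$ acts trivially.
To keep the two tori apart, the weight of a function for $\C^\times$ will be called its \emph{level}.
Finally, let $M^\times\subset M^\circ\subset M$ be the open subsets lying over $\{t\neq0\}$ and $Y^\circ$ respectively.

\section{An involution and its quotient}\label{quotient}

\subsection{The involution}\label{involution}

We first need a covariant; this is a special case of results of Kostant \cite{Kos}.

\begin{lemma}\label{kappalem}
There is a $G$-equivariant polynomial map $\kappa:\g\to V$, homogeneous of degree $m$ in the usual sense, with the following property.
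If $x$ is regular nilpotent, then $\kappa(x)$ is a highest weight vector for the unique Borel subalgebra containing $x$.
\end{lemma}

\begin{proof}
Let $e_0\in\mathfrak n$ be the sum of the simple root vectors.
Its centralizer in the adjoint group lies in $\exp\mathfrak n$, so $ge_0\mapsto gv_\lambda$ is a morphism on the regular nilpotent orbit.
Applying the cocharacter $\rho^\vee$ shows that it is homogeneous of degree $m$.
It extends to the nilpotent cone, which is normal and in which the other orbits have codimension at least two.
By complete reducibility it then lifts equivariantly to $\g$.
\end{proof}

Thus $\kappa$ is a nowhere vanishing, $\Gm$-equivariant section of $\cL$ over the divisor $t=0$ of $Y^\circ$.

\begin{lemma}\label{sigmalem}
There are a constant $c\neq0$ and an involution $\sigma(x,t,v)=(x,-t,v^*)$ of $M^\circ$ such that
$$\langle v,v^*\rangle=c\,t^{2m},\qquad \sigma(x,0,z\kappa(x))=(x,0,z^{-1}\kappa(x))\quad(z\in\C^\times).$$
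It commutes with $\Gm$, inverts $\C^\times$ and preserves $\omega$.
\end{lemma}

\begin{proof}
The form on $V$ gives a map $\cL\otimes\sigma^*\cL\to\mathcal O$ on $Y^\circ$.
If $t\neq0$ then $x=g\cdot t\lambda$ for some $g$.
The fibres of $\cL$ at $(x,t)$ and $(x,-t)$ are then $gV_\lambda$ and $gV_{-\lambda}$, which pair non-trivially.
The divisor $t=0$ is reduced and irreducible, so $\beta=t^{-k}\langle\, ,\rangle$ is a perfect pairing for a unique $k\geq0$.

On this divisor $\sigma$ is the identity, and $\beta(\kappa,\kappa)$ is an invertible function.
Since $Y_0$ is a normal cone, this function is a constant $c\neq 0$.
But $s\in\Gm$ multiplies $\beta$ by $s^{4m-2k}$, and $\kappa$ is equivariant, so $k=2m$.
Define $v^*$ by $\beta(v,v^*)=c$.
As $k$ is even and the form is symmetric, we obtain an involution.
All the assertions are now clear, except the one about $\omega$.

On $M^\times$ we may take $n=0$ in the description of $T^*\cC$, and then $v^*\in gV_{-\lambda}$.
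Hence
$$\theta=t\,(\lambda,g^{-1}dg)=t\,\frac{\langle dv,v^*\rangle}{\langle v,v^*\rangle},\qquad
\sigma^*\theta=-t\,\frac{\langle dv^*,v\rangle}{\langle v,v^*\rangle}=\theta-t\,d\log\langle v,v^*\rangle=\theta-2m\,dt.$$
Therefore $\sigma^*\omega=\omega$.
\end{proof}

The vector $v_{-\lambda}$ in \eqref{orbit} is normalized by $\langle v_\lambda,v_{-\lambda}\rangle=c$.

\subsection{Blowing up one fixed component}\label{blowup}

The fixed locus of $\sigma$ in $M^\circ$ has two components, given by $t=0$ and $v=\pm\kappa(x)$.
Let $F$ be the one with the plus sign.
Let $\hM$ be obtained by blowing up $F$ and deleting the strict transform of the divisor $t=0$.
This discards the other component.

Locally on $Y^\circ$, we can choose a fibre coordinate $z$ on $\cL$ which equals $1$ on $F$.
Then $\hM$ has the fibre coordinate $w$, where
\begin{equation}\label{chart}
z=1+tw,\qquad 1+tw\neq0.
\end{equation}
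In particular, $\hM$ is smooth, and is affine over $U^\circ$.
The actions of $\sigma$ and $\Gm$ lift to $\hM$, and we set $X^\circ=\hM/\sigma$.

\begin{proposition}\label{openprop}
The variety $X^\circ$ is smooth, and $\omega$ descends to a symplectic form on it.
The map $q:X^\circ\to\C$ is a submersion.
Its zero fibre $\Delta$ is an $\mathbb A^1$-bundle over $Y_0\cap Y^\circ$, and $X^\times:=X^\circ\setminus\Delta$ is the free quotient $M^\times/\sigma$.
\end{proposition}

\begin{proof}
The involution acts by $-1$ on the normal bundle of $F$, so it fixes the exceptional divisor $t=0$ of $\hM$ pointwise.
It acts freely elsewhere.
Thus $X^\circ$ is smooth, the exceptional divisor maps isomorphically onto $\Delta$, and $q$ is a reduced equation for $\Delta$.
Away from $\Delta$, the function $q$ is a submersion by homogeneity.

The pull-back of $\omega$ to $\hM$ is $\sigma$-invariant.
A regular form which is invariant under a reflection descends to a regular form on the quotient.
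By \eqref{chart}, the pull-back of $\omega^2$ vanishes to order exactly one along $t=0$, and so does the Jacobian of $\hM\to X^\circ$.
The descended form is therefore non-degenerate.
\end{proof}

The $V$-valued function $v+v^*-2\kappa(x)$ is $\sigma$-invariant and vanishes on $F$.
It therefore descends to $X^\circ$ and vanishes on $\Delta$.
Hence
\begin{equation}\label{beq}
b=\frac{v+v^*-2\kappa(x)}{q}
\end{equation}
is a morphism from $X^\circ$ to $V$.

\section{The orbit closure}\label{closure}

Let $A=\C[X^\circ]$.
This is a normal domain, graded by degree; we write $A_i$ for its part of degree $i$.
We will show that $X=\Spec A$ is the variety $X(\lambda)$.
The group $\C^\times$ does not act on $X^\circ$, but its weights still give a filtration of $A$.

\subsection{A filtration}

Let $R^{(n)}$ be the space of functions of level $n$ on $M^\circ$, so that
$$A\subset\C[M^\times]=\bigoplus_{n\in\Z}R^{(n)}[t^{-1}].$$
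For $\phi\in A$, let $\phi^{(n)}$ be its component of level $n$; then $\phi^{(-n)}=\sigma\phi^{(n)}$.
For $n\geq0$, let $A^{\leq n}$ consist of those $\phi$ whose components have levels between $-n$ and $n$.
We call $t^{2n}\phi^{(n)}$ the \emph{symbol} of $\phi\in A^{\leq n}$.
Put $R=\bigoplus_{n\geq0}R^{(n)}$.

\begin{lemma}\label{symbollem}
The symbol of an element of $A^{\leq n}$ belongs to $R^{(n)}$.
Taking symbols identifies $\gr A$ with a subalgebra $B=\bigoplus B^{(n)}$ of $R$, and $B^{(0)}=A^{\leq0}=\C[U]$.
\end{lemma}

\begin{proof}
In a chart \eqref{chart}, write $\phi=\sum_{|j|\leq n}c_jz^j$, where the $c_j$ are local functions on $Y^\circ$ with possible poles along $t=0$.
Then $z^n\phi$ is a polynomial in $w$ which is regular along $t=0$, so all of its coefficients are regular.
The coefficient of $w^{2n}$ is $t^{2n}c_n$.
This proves the first assertion.
Symbols are multiplicative, and the symbol of $\phi\in A^{\leq n}$ is zero exactly when $\phi\in A^{\leq n-1}$.
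Finally, $A^{\leq0}=\C[Y^\circ]^\sigma=\C[U]$ by normality of $Y$.
\end{proof}

Let $A^\flat\subset A$ be the algebra of polynomials in $(x,b)$, and let $B^\flat\subset R$ be the algebra of polynomials in $(x,v)$.
If a polynomial $P(x,v)$ is homogeneous of degree $n$ in $v$, then $P(x,b)$ lies in $A^{\leq n}$ and has symbol $P(x,v)$.
Thus $B^\flat\subset\gr A^\flat\subset B\subset R$.

\begin{lemma}\label{finitelem}
The algebra $R$ is finite over $B^\flat$.
Hence $B$ is finitely generated, and $A$ is finite over $A^\flat$.
The open subset of $\Spec B$ where some element of positive level is non-zero is $M$.
\end{lemma}

\begin{proof}
The complement of $Y^\circ$ in $\tY$ has codimension two, so $R$ is the ring of functions on the total space of $\cL$ over $\tY$.
The map $(x,v)$ from this total space to $\cS\times V$ is proper, which gives the first assertion.
The second follows from the inclusions above.

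Over $\cS\times(V\setminus\{0\})$ the same map is a closed embedding of $M$: the vector $v$ determines the point of $\cB$, and \eqref{eigen} determines $t$.
So $B^\flat$, $B$ and $R$ become equal on inverting any coordinate of $v$.
Since $B$ is integral over $B^\flat$, these coordinates have the same zero set in $\Spec B$ as all the elements of positive level.
\end{proof}

\begin{proposition}\label{orbitprop}
The variety $X$ is isomorphic to $X(\lambda)$.
\end{proposition}

\begin{proof}
A point of $T^*\cC$ with $t\neq0$ can be written $(s^2g\lambda,s^2,s^{2m}gv_\lambda)$.
If it lies in $M^\times$, then $v^*=s^{2m}gv_{-\lambda}$, and
$$(x,b)=\big(s^2g\lambda,\ s^{2m-4}g(v_\lambda-2\kappa(\lambda)+v_{-\lambda})\big).$$
So the image of $M^\times$ under $(x,b)$ is $\Omega_\lambda\cap(\cS\times V)$, and $A^\flat$ is the coordinate ring of its closure.

The ring $\C[M^\times]$ is generated by $t^{\pm1}$ and the coordinates of $x$, $v$ and $v^*$.
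We recover $v+v^*$ from \eqref{beq}, and then $v-v^*$ from the identity $x\cdot(v+v^*)=(\lambda,\lambda)t(v-v^*)$.
Thus $A^\flat[t^{\pm1}]=\C[M^\times]$.
Taking $\sigma$-invariants gives $A^\flat[q^{-1}]=A[q^{-1}]$.
As $A$ is normal and finite over $A^\flat$, it is the normalization.
\end{proof}

\begin{remark}\label{a2remark}
Take $\g=\mathfrak{sl}_2$ and $m=4$.
Then $f=0$, so there is no slicing.
In terms of binary forms we have $\kappa(x)=x^4$, and the vector in \eqref{orbit} is $\xi^8-2\xi^4\eta^4+\eta^8$.
Its coordinates in the standard basis of \cite[\S 3.1]{FJLS} are $(1,-\frac1{35},1)$.
These satisfy the condition ``$ac=1225b^2$'' found there, so the closure of $\Omega_\lambda$ is $a_2/\mathfrak{S}_2$.
\end{remark}

\subsection{Degrees}

\begin{lemma}\label{degreelem}
A homogeneous element of $A^{\leq n}\setminus A^{\leq n-1}$ has degree at least $n(2a-4)$.
Consequently $A_i=\C[U]_i$ for all $i\leq d$.
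In particular $A_0=\C$, and every non-constant homogeneous function has degree at least $4$.
\end{lemma}

\begin{proof}
The coordinate of $v$ along a vector of weight $\nu$ has degree $2m+\nu(h)\geq 2m-\lambda(h)=2a$.
Thus elements of $B^\flat$ of level $n$ have degree at least $2an$.
The same bound holds in $R$.
Indeed, let $\phi\in R^{(n)}$ be non-zero of degree $i$.
It satisfies an equation $\phi^k+\sum_{j=1}^k c_j\phi^{k-j}=0$, with $c_j\in B^\flat$ of level $jn$ and degree $ji$, and some $c_j$ is non-zero.

Passing to the symbol raises the degree by $4n$, which proves the first assertion.
The others follow from \eqref{gap}, \eqref{Ueq} and the table in \S\ref{notation}.
\end{proof}

So $X$ is a cone, whose vertex we denote by $0$.

\subsection{Smoothness away from the vertex}

Let $p:X\to U$ be the natural map.
Since $X^\circ$ is affine over $U^\circ$, we have $p^{-1}(U^\circ)=X^\circ$.
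It remains to understand the fibre $p^{-1}(f)$.

\begin{proposition}\label{isolatedprop}
The fibre $p^{-1}(f)$ has dimension at most two.
The variety $X$ has symplectic singularities, and its singular locus is $\{0\}$.
\end{proposition}

\begin{proof}
Let $\mathfrak m\subset\C[U]$ be the ideal of $f$.
Then $\gr(A/\mathfrak mA)$ is a quotient of $B/\mathfrak mB$.
By Lemma~\ref{finitelem}, the spectrum of $B/\mathfrak mB$ consists of one point together with the preimage of $\bigcup L_i$ in $M$.
This gives the bound on the dimension.

Consider the Rees algebra $\bigoplus_{n\geq0}A^{\leq n}u^n\subset A[u]$, and let $\mathcal X$ be its spectrum.
The map $u:\mathcal X\to\mathbb A^1$ is flat, with fibre $X$ over $1$ and fibre $\Spec B$ over $0$.
Choose finitely many homogeneous $\phi_j\in A^{\leq n_j}$, with $n_j>0$, whose symbols are non-zero and generate $B$ over $\C[U]$.
Their degrees $d_j$ are positive by Lemma~\ref{degreelem}.
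The Rees algebra is generated over $\C[U]$ by $u$ and the $\phi_ju^{n_j}$.
It carries an action of a two-dimensional torus, for which these generators have weights $(0,1)$ and $(d_j,n_j)$.

Let $y\in p^{-1}(f)\setminus\{0\}$, so that some $\phi_j(y)$ is non-zero.
Among such indices, choose $k$ with $d_k/n_k$ maximal.
Apply the element $(s^{-n_k},s^{d_k})$ of the torus to $y\in X\subset\mathcal X$.
At the resulting point, $\mathfrak m$ still vanishes, and
$$u=s^{d_k},\qquad \phi_ju^{n_j}=s^{d_kn_j-n_kd_j}\,\phi_j(y).$$
By the choice of $k$, there is a limit as $s\to0$.
It is a point of $\Spec B$ at which the symbol of $\phi_k$ is non-zero, so it lies in the smooth open subset $M$.
By flatness, $u$ is a smooth morphism at this point.
The locus where $u$ is smooth is open and torus-stable, and so contains $y$.
Thus $X$ is smooth at $y$.

The complement of $X^\circ$ has codimension at least two.
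Hence $\omega$ extends to $X\setminus\{0\}$, and its top power has no zeros there.
By \cite[(1.2)]{Bea}, $X$ has symplectic singularities.
Finally, if $X$ were smooth at $0$, then $\omega$ would be a regular form on $X$.
This is impossible, since $\omega$ has degree $2$ and non-constant functions have degree at least $4$.
\end{proof}

\section{Topology of the link}\label{topology}

The link of $X$ is homotopy equivalent to $X\setminus\{0\}$.
By Prop.~\ref{isolatedprop}, the inclusion $X^\circ\subset X\setminus\{0\}$ induces isomorphisms on $\pi_1$ and $H_2$.
Since $q$ is homogeneous, $q:X^\times\to\C^\times$ is a fibre bundle.
Its fibre over $1$ is $M_1=t^{-1}(1)\subset M$, which is a $\C^\times$-bundle over $Y_1=\cS\cap G\cdot\lambda$.

\begin{proposition}\label{pi1prop}
The link of $X$ is simply connected.
\end{proposition}

\begin{proof}
By (S3) and (S4), $Y_1$ is simply connected and $\pi_2(Y_1)=H_2(Y_1)$ has a basis given by the $L_i$.
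The boundary map $\pi_2(Y_1)\to\pi_1(\C^\times)=\Z$ sends $L_i$ to $\pm\lambda_i$, so it is surjective.
Hence $M_1$ is simply connected, and $q$ induces an isomorphism $\pi_1(X^\times)\cong\Z$.
As $q$ vanishes to order one on $\Delta$, this group is generated by a small loop around $\Delta$.
The loop is contractible in $X^\circ$, and $\pi_1(X^\times)\to\pi_1(X^\circ)$ is surjective.
\end{proof}

\begin{proposition}\label{H2prop}
We have $H_2(X\setminus\{0\},\Z)\cong(\Z/2)^j$ with $r-3\leq j\leq r-1$.
In type $E_8$, $j=7$.
\end{proposition}

\begin{proof}
By the previous proof, $H_2(M_1)$ is a sublattice of $H_2(Y_1)$ of rank $r-1$.
The monodromy of $q$ is the action of $\sqrt{-1}\in\Gm$.
It covers the map $x\mapsto-\gamma(\sqrt{-1})x$ of $Y_1$.
The lines $L_i$ form a basis of $H_2(\cB)$, so the inclusion $Y_1\subset G\cdot\lambda=G/T$ is an isomorphism on $H_2$.
On $G/T$ our map is homotopic to $gT\mapsto gw_0T$, which acts on $H_2$ as $w_0=-1$.
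The Wang sequence now gives $H_2(X^\times)\cong(\Z/2)^{r-1}$.

In the Gysin sequence
$$H_1(\Delta)\to H_2(X^\times)\to H_2(X^\circ)\to H_0(\Delta)\to H_1(X^\times),$$
the last map is an isomorphism.
Moreover $H_1(\Delta)=H_1(Y_0\setminus\{f\})$ has order $4$, $2$ or $1$ in types $D_r$, $E_7$ and $E_8$ respectively.
The result follows.
\end{proof}

\begin{corollary}\label{factorialcor}
The analytic local ring of $X$ at $0$ is factorial.
\end{corollary}

\begin{proof}
Symplectic singularities are rational \cite[Prop.~1.3]{Bea}, so $X$ has depth four at $0$.
If $\mathcal U$ is a small contractible Stein neighbourhood of $0$, then $H^1(\mathcal U\setminus\{0\},\mathcal O)=0$ by \cite{Sch}.
The Picard group of $\mathcal U\setminus\{0\}$ therefore embeds in the second integral cohomology group of the link.
That group is zero by Props.~\ref{pi1prop} and~\ref{H2prop}.
\end{proof}

\section{Automorphisms}\label{automorphisms}

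By \eqref{Ueq} and (S1), $U$ is a hypersurface in $\C^4$, with an equation $P$ of degree $2d$.
Its coordinates are $q$ and lifts of the three generators of $\C[Y_0]$.
Let $\delta_1\leq\delta_2\leq\delta_3<\delta_4=d$ be their degrees.
The equation has no linear term.
By Lemma~\ref{degreelem}, any minimal set of homogeneous generators of $A$ therefore has exactly four members of degree at most $d$, and they generate $\C[U]$.
In particular, $\C[U]$ is determined by the graded ring $A$: it is generated by the four generators of lowest degree.

\subsection{Reduction to graded isomorphisms}

Let $\eu$ be the Euler derivation, which acts on $A_i$ as multiplication by $i$.

\begin{lemma}\label{derlem}
Every homogeneous derivation $\xi$ of $A$ of degree $k\leq0$ is a scalar multiple of $\eu$.
\end{lemma}

\begin{proof}
By Lemma~\ref{degreelem}, $\xi$ preserves $\C[U]$.
Lift its restriction to a homogeneous vector field $\tilde\xi$ on $\C^4$.
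Then $\tilde\xi P$ is a constant multiple of $P$, and is zero if $k<0$.
After subtracting a multiple of $\eu$, we may assume that $\tilde\xi P=0$.
Since $U^\circ$ is smooth, the partial derivatives $P_i$ form a regular sequence.
So $\tilde\xi$ is a polynomial combination of the fields $P_i\partial_j-P_j\partial_i$.
These have degree $2d-\delta_i-\delta_j>0$, whence $\tilde\xi=0$.

Thus $\xi$ is tangent to the fibres of $p$, which are curves on $X^\times$.
So is the Hamiltonian field $\xi_q=2t\,\xi_t$, because $\xi_t$ generates the action of $\C^\times$.
By Prop.~\ref{openprop}, $\xi_q$ has no zeros on $X^\circ$.
Hence $\xi=\phi\,\xi_q$ with $\phi\in A$ of degree $k-2<0$, and so $\xi=0$.
\end{proof}

Let $\hA=\prod_iA_i$ be the completed local ring at $0$, with its descending filtration by degree.
We use primes for the objects attached to a second admissible weight $\lambda'$ of a Lie algebra $\g'$.

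\begin{lemma}\label{filteredlem}
Every isomorphism $\psi:\hA\to\hA'$ preserves the filtrations by degree.
It therefore induces a graded isomorphism $A\to A'$.
\end{lemma}

\begin{proof}
The homogeneous components of $\psi\circ\eu\circ\psi^{-1}$ are derivations of $A'$.
By Lemma~\ref{derlem}, this operator is the sum of $\mu\,\eu'$, for some scalar $\mu$, and terms of positive degree.
If $0\neq\phi\in A_i$, then $\psi(\phi)$ is an eigenvector with eigenvalue $i$.
So the degree $j$ of its lowest term satisfies $\mu j=i$.
Now $\psi$ identifies the two maximal ideals, and both begin in degree $4$.
Hence $\mu=1$.
The same argument applies to $\psi^{-1}$.
\end{proof}

\subsection{Graded isomorphisms}

\begin{proposition}\label{gradedprop}
If there is a $\Gm$-equivariant isomorphism $\psi:X\to X'$, then some isomorphism of Dynkin diagrams carries $\lambda$ to $\lambda'$.
Every $\Gm$-equivariant automorphism of $X$ is a dilation.
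\end{proposition}

\begin{proof}
\emph{Step 1.} We may assume that $\psi$ is symplectic.
Indeed, $\psi^*\omega'$ is closed of degree $2$, and $\iota_{\eu}\psi^*\omega'=\iota_\xi\omega$ for a vector field $\xi$ of degree $0$.
By Lemma~\ref{derlem}, $\xi=\mu\,\eu$.
Applying the exterior derivative gives $\psi^*\omega'=\mu\omega$, and we can remove $\mu$ by a dilation.

\emph{Step 2.} We show that $\psi$ induces an isomorphism $M\to M'$.
As noted above, $\psi^*\C[U']=\C[U]$.
This is a Poisson subalgebra of $A$.
Its Poisson centre is $\C[q]$, because the non-zero fibres of $q$ in $U$ are connected symplectic reductions of $M$.
Hence $\psi^*q'=\mu^2q$ for some $\mu\neq0$.

The double cover $M^\times\to X^\times$ is obtained by adjoining a square root of $q$.
So $\psi$ lifts to a symplectic isomorphism $M^\times\to M'^\times$ with $\psi^*t'=\mu t$.
The operator $\{t,\cdot\}$ on $\C[M^\times]$ has the integers as its eigenvalues, and its eigenspaces are the levels.
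It follows that $\mu=\pm1$, and we choose the lift with $\mu=1$.
This lift preserves $t$ and the levels, so it preserves symbols, and $\psi^*B'=B$.
By Lemma~\ref{finitelem}, it extends to a $\C^\times$-equivariant symplectic isomorphism $M\to M'$.

We obtain an isomorphism $\tY\to\tY'$ over $\C$ which identifies $\cL$ with $\cL'$.
It must match up the complete curves $L_i$, preserving their incidences and the integers $\lambda_i$.
This proves the first statement.

\emph{Step 3.} Suppose that $X'=X$.
The graded symplectic automorphisms of $X$ form a linear algebraic group, whose Lie algebra is zero by Lemma~\ref{derlem}.
So $\psi$ has finite order.
No non-trivial diagram automorphism fixes $\lambda$, so $\psi$ preserves each $L_i$.
It therefore fixes three points on the line at the branch node, and hence the whole line.

Let $y$ be a point of this line.
Since $\psi$ preserves the reduced symplectic form on $\tY_0$, both of its eigenvalues on $T_y\tY_0$ are $1$.
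It also preserves $t$, so it acts unipotently on $T_y\tY$.
Being of finite order, $\psi$ is the identity on $\tY$.
Thus it multiplies $v$ by a unit of $\C[Y]$, that is, by a constant $z$.
Then
$$q\,\psi^*b=zv+z^{-1}v^*-2\kappa(x).$$
On the divisor $t=0$ of $\hM$, the left side vanishes and the right side is $(z+z^{-1}-2)\kappa(x)$.
Hence $z=1$.
\end{proof}

\section{A six-dimensional singularity}\label{six}

In this section we remove the action of $G$ by a Hamiltonian reduction instead of a slice.
Let $G=\PGL_2^5$, let $\lambda$ be the sum of the five simple roots, and let $V=\mathfrak{sl}_2^{\otimes5}$.
Then $m=5$, and we take $\kappa(x)=x_1\otimes\dots\otimes x_5$.
A point $(x,t,v)$ of $T^*\cC$ determines five lines $\ell_i\subset\C^2$, and $x_i$ acts on $\ell_i$ by the scalar $t$.
Let $\Gm$ act by $(s^2x,s^2t,s^{10}v)$.
The diagonal subgroup $G_0=\PGL_2$ has moment map $\sum x_i$.

\subsection{The reduction}

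Set
$$N=\Big\{(x,t):\sum x_i=0,\ \det x_i=-t^2\text{ for all }i\Big\},\qquad Y=N/\!\!/G_0.$$
Let $N^\circ\subset N$ be the open subset where the $x_i$ are all non-zero and have no common eigenvector.
The group $G_0$ acts freely on it with closed orbits, and we put $Y^\circ=N^\circ/G_0$.
Define $\sigma$, $q$, $U$ and $U^\circ=Y^\circ/\sigma$ as before; then \eqref{Ueq} still holds.

Call a point of $T^*\cC$ \emph{stable} if no common eigenline of the $x_i$ equals three or more of the $\ell_i$.
By the Hilbert--Mumford criterion, this is stability of its image in $T^*\cC/\C^\times$ with respect to $\mathcal O(2,2,2,2,2)$.
It coincides with semistability, since $5$ is odd.
Let $M$ be the quotient by $G_0$ of the set of stable points with $\sum x_i=0$, and let $\tY=M/\C^\times$.
The fibres of $t$ on $\tY$ are hyperpolygon spaces \cite{Kon}.

\begin{lemma}\label{sixlem}
(a) $Y$ and the scheme $Y_0$ are normal varieties of dimensions $5$ and $4$. The complement of $Y^\circ$ lies in $Y_0$ and has dimension two.

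(b) $M$ is a smooth symplectic sixfold and a principal $\C^\times$-bundle over $\tY$. The map $\tY\to Y$ is projective, and is an isomorphism over $Y^\circ$. The complement of $Y^\circ$ in $\tY$ has dimension at most three, and the fibre over the vertex has dimension two.

(c) The fibre $M_1=t^{-1}(1)$ is simply connected.
\end{lemma}

\begin{proof}
(a) A common eigenvector gives a relation $\pm t\pm\dots\pm t=0$ with five terms.
So $t=0$ on $N\setminus N^\circ$.
Three nilpotent matrices with sum zero are proportional.
Thus $N\setminus N^\circ$ consists of tuples of two kinds: those whose entries are all proportional, and those with exactly one zero entry and no common eigenvector.
Each kind forms a set of dimension five.
The first maps to the vertex of $Y$, and the second to a union of surfaces.

On $N^\circ$ the map $t$ is smooth of relative dimension seven, since a moment map is a submersion where the action is free.
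Hence $N$ and $N_0$ are complete intersections which are smooth in codimension one.
They are therefore normal, and they are connected because they are cones.
Taking invariants proves (a).

(b) The stabilizer of a point of $T^*\cC/\C^\times$ is the group of units of a subalgebra of $\mathrm{Mat}_2$, modulo scalars.
It is connected, and so is trivial at stable points.
The first two sentences now follow from Hamiltonian reduction and geometric invariant theory, since a non-zero $x_i$ and its eigenvalue $t$ determine $\ell_i$.
For the dimensions, note that $\ell_i$ can vary only when $x_i=0$.
Counting these lines as well, tuples of the first (resp.\ second) kind depend on five (resp.\ six) parameters.
We subtract $\dim G_0=3$.

(c) The map $t:\tY\to\C$ is smooth and $\Gm$-equivariant, and $\tY$ is projective over a cone.
So it is topologically trivial, as in \cite[\S 4]{Slo2}.
By (b), $\tY_0$ is irreducible.
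It contains as an open subset the cotangent bundle of the quintic del Pezzo surface $(\mathbb P^1)^5/\!\!/G_0$, and so is simply connected.
On this surface $\mathcal O(2,2,2,2,2)$ descends to the anticanonical bundle, which has degree one on a line.
Hence $\pi_2(Y_1)\to\pi_1(\C^\times)$ is surjective.
\end{proof}

\subsection{The singularity}

The pairing $\langle\, ,\rangle$, the covariant $\kappa$ and the form $\theta$ are $G_0$-invariant, so they descend to the reduction.
With Lemma~\ref{sixlem} in place of (S1) and (S2), the proofs of Lemma~\ref{sigmalem}, Prop.~\ref{openprop} and Lemma~\ref{symbollem} apply unchanged (reading $\omega^3$ for $\omega^2$).
We obtain a smooth symplectic sixfold $X^\circ$, affine over $U^\circ$, and a filtered algebra $A=\C[X^\circ]$.

\begin{proposition}\label{sixprop}
The variety $X=\Spec A$ is a conical symplectic sixfold with singular locus $\{0\}$ and simply connected link.
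Its non-constant homogeneous functions have degree at least $4$.
\end{proposition}

\begin{proof}
Let $A^\flat$ and $B^\flat$ now consist of the $G_0$-invariant polynomials in $(x,b)$ and $(x,v)$ respectively.
We still have $B^\flat\subset\gr A^\flat\subset B\subset R$.
By \eqref{eigen} and the construction of the quotient, $\tY=\Proj B^\flat$, and $M$ is the open subset of $\Spec B^\flat$ where some element of positive level is non-zero.
By Lemma~\ref{sixlem}(b), $R$ is the full ring of sections of $\mathcal O(1)$ on $\tY$, so it is finite over $B^\flat$.
This gives all the conclusions of Lemma~\ref{finitelem}.

The coordinates of $v$ have degree $10$.
The proof of Lemma~\ref{degreelem} then shows that homogeneous elements of $A^{\leq n}\setminus A^{\leq n-1}$ have degree at least $6n$.
There is no non-zero invariant linear function of $x$, so the non-constant homogeneous elements of $\C[U]$ have degree at least $4$.

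The one new feature is that $U\setminus U^\circ$ is larger than the vertex.
We claim that its other points are not in the image of $p:X\to U$.
The fifth tensor factors of $v$ and $v^*$ are nilpotent elements of Borel subalgebras containing $x_5$, so they are orthogonal to $x_5$ for the trace form.
Also $\mathrm{tr}(x_5^2)=2q$.
Contracting the fifth factor of \eqref{beq} with $x_5$, we find
$$\iota_{x_5}b=-4\,x_1\otimes x_2\otimes x_3\otimes x_4,$$
and similarly for the other indices.
These identities hold on the closure $\overline\Omega\subset\g\oplus V$ of the set of pairs $(x,b)$.
So if one $x_i$ vanishes at a point of $\overline\Omega$, then a second one does, and $x$ maps to the vertex of $U$.
Since $p$ factors through $\Spec A^\flat=\overline\Omega/\!\!/G_0$, the claim follows.

Thus $X$ is the union of $X^\circ$ and the fibre over the vertex.
The proof of Prop.~\ref{isolatedprop} shows that this fibre has dimension at most three, that $X$ is symplectic, and that its singular locus is $\{0\}$.
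By Lemma~\ref{sixlem}(c), the proof of Prop.~\ref{pi1prop} also applies.
\end{proof}

\begin{lemma}\label{sixfields}
Let $\xi$ be a holomorphic vector field on the germ $(X,0)$ which preserves some symplectic form $\omega_1$.
Then all homogeneous components of $\xi$ have positive degree.
\end{lemma}

\begin{proof}
The orbifold $Z=(X\setminus\{0\})/\Gm$ is Fano, because the volume form $\omega^3$ has positive degree.
It has a K\"ahler metric of positive Ricci curvature by Yau's theorem.
By Bochner's vanishing theorem, $H^0(Z,\Omega_Z^k(j))=0$ for $k>0$ and $j\leq0$.
Let $\eta$ be a $2$-form of degree $j\leq0$ on $X\setminus\{0\}$.
Applying the vanishing first to $\iota_{\eu}\eta$ and then to $\eta$, we get $\eta=0$.
Raising both indices with $\omega$, we deduce that non-zero homogeneous bivector fields have degree greater than $-4$.

The link is simply connected and $X$ is normal, so $\xi$ is the contraction of the bivector $\omega_1^{-1}$ with $d\phi$ for some holomorphic function $\phi$.
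The non-constant components of $\phi$ have degree at least $4$, and the lemma follows.
\end{proof}

\section{Singularities and metrics without symmetries}\label{final}

\begin{proof}[Proof of the Main Theorem]
Part (a) follows from Prop.~\ref{orbitprop}, Lemma~\ref{degreelem} and Prop.~\ref{isolatedprop}.
Part (b) was proved in \S\ref{topology}.
Part (d) follows from Lemma~\ref{filteredlem} and Prop.~\ref{gradedprop}.

For (c), the kernel of the action of $\Gm$ on $X$ is $\{\pm1\}$, since $-1$ acts trivially and $\gcd(4,d)=2$.
Lemma~\ref{filteredlem} and Prop.~\ref{gradedprop} give a homomorphism
\begin{equation}\label{lead}
\mathrm{Aut}(\hA)\longrightarrow\Gm/\{\pm1\},
\end{equation}
which is split by the dilations.
Its kernel acts unipotently on each of the finite-dimensional quotients $\hA/\prod_{j\geq i}A_j$.
A symplectic automorphism maps to a dilation which preserves the Poisson bracket, so it lies in the kernel.
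The kernel contains no non-trivial reductive group.
\end{proof}

For the statements about metrics we use the following.

\begin{theorem}[{Odaka \cite[Cor.~1.3]{Oda}}]\label{odaka}
Every symplectic singularity is analytically isomorphic to the vertex of a conical symplectic variety whose smooth locus carries a hyperk\"ahler cone metric $(g,I,J,K)$, with $I$ the given complex structure.
\end{theorem}

We will not need this isomorphism to respect the symplectic forms or the gradings.

Let $X$ be one of our singularities, of dimension $2n=4$ or $6$, and apply Thm.~\ref{odaka}.
As the singularity is isolated, the link $\Sigma$ of the resulting cone is a compact $3$-Sasakian manifold.
It is homotopy equivalent to $X\setminus\{0\}$, hence simply connected.
The cone is not flat, because $X$ is singular.
By Gallot's theorem \cite{Gal} it is irreducible, and by Berger's list its holonomy group is $\Sp(n)$.
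Its algebra of parallel endomorphisms is therefore spanned by $1,I,J,K$.
The action of isometries on this algebra gives a homomorphism
$$\pi:\Isom(\Sigma)\to\SO(3).$$
It is surjective, since the three Reeb fields generate rotations of $I,J,K$ \cite[Ch.~13]{BG}.
Let $\omega_1=\omega_J+\sqrt{-1}\,\omega_K$ be the parallel holomorphic symplectic form.

\begin{proof}[Proof of Cor.~\ref{metriccor}]
Take $X=X(\lambda)$ and $\Sigma=\Sigma(\lambda)$.
Let $\Gamma$ be the preimage under $\pi$ of the group of order two generated by $(I,J,K)\mapsto(I,-J,-K)$.
Then $\Gamma$ is a compact group of holomorphic automorphisms of the germ $(X,0)$.
A compact group of unipotent matrices is trivial, so \eqref{lead} is injective on $\Gamma$.
Moreover, $\Gamma$ preserves $\omega_1^2$, which is the product of $\omega^2$ and a unit.
Comparing terms of lowest degree, we see that the image of $\Gamma$ lies in $\{s:s^4=1\}/\{\pm1\}$.
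So $|\Gamma|\leq2$, and $\pi$ is an isomorphism.
By part (b) of the Main Theorem, the types $D_r$ give infinitely many homotopy types.

The quotient $O=\Sigma/\SO(3)$ is a compact self-dual Einstein orbifold of positive scalar curvature \cite[Ch.~13]{BG}.
One recovers $\Sigma$ as its Konishi bundle, the bundle of oriented orthonormal frames in the half of $\Lambda^2$ on which the Weyl tensor vanishes.
Since $\Sigma$ is simply connected, $O$ has trivial orbifold fundamental group.
The other half of the Weyl tensor is non-zero, as the cone is not flat.
So an isometry of $O$ preserves the orientation, and lifts to an isometry of $\Sigma$ which commutes with $\SO(3)$.
It is trivial because $\SO(3)$ has trivial centre.

Similarly, a local Killing field on $O$ lifts to a local Killing field on $\Sigma$ which commutes with $\mathfrak{so}(3)$.
As $\Sigma$ is real analytic and simply connected, this field extends to $\Sigma$ by Nomizu's theorem \cite{Nom}.
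It is then a central element of $\mathfrak{so}(3)$, and so is zero.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{sixthm}]
Let $X$ be as in Prop.~\ref{sixprop}.
By Lemma~\ref{sixfields}, a vector field preserving a symplectic form on $(X,0)$ acts nilpotently on every space of jets at $0$.
It cannot generate a non-trivial action of $\C^\times$ or of a circle.
Applied to $\omega$, this proves the first statement.
Applied to $\omega_1$, it shows that the compact group $\ker\pi$ is finite.
\end{proof}

\end{document}
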